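\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\res}{\operatorname{res}}
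\newcommand{\SL}{\operatorname{SL}}

\title[A power saving for threefolds of bidegree $(1,2)$]
{A power saving in Manin's conjecture for smooth threefolds of bidegree $(1,2)$ in $\PP^2\times\PP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45, 14G05}
\keywords{Bihomogeneous varieties, Manin's conjecture, secondary term, expansion in $\SL_2(\F_p)$}

\begin{document}

\begin{abstract}
For every smooth threefold of bidegree $(1,2)$ in $\PP^2\times\PP^2$ defined over $\Q$, we prove that the number of rational points of anticanonical height at most $B$ on a natural open subset is $cB\log B+c'B+O(B^{1-\delta})$. Here $c$ is Peyre's constant, $c'$ is explicit and $\delta>0$ is absolute.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\bQ=(Q_0,Q_1,Q_2)$ be a triple of integral ternary quadratic forms such that the hypersurface $V\subset\PP^2\times\PP^2$ given by
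\[
F(\x,\y)=x_0Q_0(\y)+x_1Q_1(\y)+x_2Q_2(\y)=0
\]
is smooth. Then $V$ is a Fano threefold of Picard rank $2$. The fibers of the first projection $\varphi_1$ are conics, and those of the second projection $\varphi_2$ are lines. If $H$ is the standard height on $\PP^2(\Q)$, attached to the maximum norm, then $\mathbf{H}(\x,\y)=H(\x)^2H(\y)$ is an anticanonical height on $V$.

Rational points may accumulate on the singular conics. We therefore let $\Delta(\x)$ be the discriminant of $F(\x,\cdot)$, we fix any non-zero form $G\in\Z[\y]$, possibly constant, and we let $U\subset V$ be the open subset where $\Delta(\x)G(\y)\neq0$. We set
\[
N_{U,\mathbf{H}}(B)=\#\{(\x,\y)\in U(\Q):\mathbf{H}(\x,\y)\leq B\}.
\]
The conjectures of Manin \cite{FMT} and Peyre \cite{Peyre} assert that $N_{U,\mathbf{H}}(B)\sim cB\log B$. For a biprojective hypersurface, Peyre's constant can be expressed through local densities (see \cite{Schindler}), and in our case it is
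\begin{equation}\label{constant}
c=\frac14\,\sigma_\infty\prod_p\sigma_p,
\end{equation}
where
\begin{align*}
\sigma_\infty&=\lim_{t\to0^+}\frac1{2t}\vol\{(\x,\y)\in[-1,1]^6:|F(\x,\y)|\leq t\},\\
\sigma_p&=\lim_{k\to\infty}p^{-5k}\#\{(\x,\y)\bmod p^k:p\nmid\x,\ p\nmid\y,\ p^k\mid F(\x,\y)\}.
\end{align*}
The strong form of Manin's conjecture asks in addition for a secondary term and an error term saving a power of $B$.

The most studied example is the diagonal threefold
\begin{equation}\label{diagonal}
x_0y_0^2+x_1y_1^2+x_2y_2^2=0,
\end{equation}
with $G=y_0y_1y_2$, for which Le Boudec \cite{LB} proved that $N_{U,\mathbf{H}}(B)\asymp B\log B$. Asymptotic formulae have since been found for several related varieties, after the removal of a thin set: by Browning and Heath-Brown \cite{BHB} for the analogue of \eqref{diagonal} in $\PP^3\times\PP^3$, by Bonolis, Browning and Huang \cite{BBH} for a family of threefolds of bidegree $(1,2)$ in $\PP^1\times\PP^3$, and by Heath-Brown and Loughran \cite{HBL} for quintic del Pezzo surfaces with a conic bundle. Browning, Munshi and Wang \cite{BMW} have counted the integral solutions of \eqref{diagonal} with a smooth weight on a cube of side $B$. They obtain a main term of order $B^3\log B$ and an error $O(B^3(\log B)^\eps)$, and they raise the problem of confirming Manin's conjecture for the threefold.

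We prove the strong form of the conjecture for every $V$. To describe the secondary term, we introduce the constants of the fibers,
\begin{align*}
c_1(\x)&=\lim_{Y\to\infty}Y^{-1}\#\{\y:(\x,\y)\in U(\Q),\ H(\y)\leq Y\},\\
c_2(\y)&=\lim_{X\to\infty}X^{-2}\#\{\x:(\x,\y)\in U(\Q),\ H(\x)\leq X\}.
\end{align*}

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ such that
\[
N_{U,\mathbf{H}}(B)=cB\log B+(\gamma_1+\gamma_2-c)B+O(B^{1-\delta}),
\]
where $c>0$ is given by \eqref{constant}, and
\[
\gamma_1=\lim_{T\to\infty}\Bigg(\sum_{H(\x)^2\leq T}\frac{c_1(\x)}{H(\x)^2}-c\log T\Bigg),\qquad
\gamma_2=\lim_{T\to\infty}\Bigg(\sum_{H(\y)\leq T}\frac{c_2(\y)}{H(\y)}-c\log T\Bigg).
\]
\end{theorem}

This applies in particular to the counting function of \cite{LB}, with $c=\sigma_\infty/(4\zeta(2)\zeta(3))$. Theorem \ref{main} comes from an estimate in which the two heights are bounded independently. Let $N_U(X,Y)$ be the number of points of $U(\Q)$ with $H(\x)\leq X$ and $H(\y)\leq Y$.

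\begin{theorem}\label{boxes}
There is an absolute constant $\eta>0$ such that, for all $X,Y\geq1$,
\[
N_U(X,Y)=cX^2Y\left(1+O(\min\{X,Y\}^{-\eta})\right)
\quad\text{and}\quad
\sum_{H(\x)\leq X}c_1(\x)=cX^2+O(X^{2-\eta}).
\]
\end{theorem}

We also obtain a secondary term and a power saving in an unweighted version of the problem studied in \cite{BMW}.

\begin{corollary}\label{cubic}
There is an absolute constant $\delta>0$ such that the number of $(\x,\y)\in\Z^6\cap[-B,B]^6$ with $F(\x,\y)=0$, $\y\neq\mathbf{0}$ and $\Delta(\x)G(\y)\neq0$ is
\[
4\zeta(2)B^3\left(c\log B+\gamma_2+c(\gamma-1)\right)+O(B^{3-\delta}),
\]
where $\gamma$ is Euler's constant.
\end{corollary}

The exponents which our method produces are very small, and we have not computed them.

We now outline the argument. Counting in the fibers of $\varphi_2$ succeeds when $X/Y$ is large, and counting in the fibers of $\varphi_1$ succeeds when $Y/X$ is large (section \ref{fibrations}). When $X\asymp Y$, the fibers of either projection contain only $O(1)$ of our points on average. This critical range contributes an amount of order $B$, so the secondary term requires an asymptotic formula there.

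In section \ref{critical} we cover the points $\y$ almost uniformly by lines $\bl$ of height slightly larger than $Y^{1/2}$. Above such a line, the equation $F=0$ turns into a bilinear congruence in two pairs of variables. The modulus is the value $C(\bl)$ of a cubic form, and the variables have about the size of its square root. We only use lines for which $C(\bl)$ has three prime factors $p,q,r$ of prescribed sizes. Solving the congruence modulo $qr$ leaves a large family of bilinear congruences modulo $p$, that is, of M\"obius transformations of $\PP^1(\F_p)$. In section \ref{congruence} we show that this family does not concentrate in cosets of proper subgroups, unless there is an abnormally small solution. The expansion theorem of Bourgain and Gamburd \cite{BG}, which rests on work of Helfgott \cite{Helfgott}, then gives the saving. Finally, the range obtained in this way overlaps the one accessible through $\varphi_1$, and comparing the two gives the average of $c_1(\x)$.

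Several ingredients have precedents. Slicing by linear subspaces of small height is used for upper bounds in \cite{BHB2}, and covering almost uniformly with a convenient set of moduli is the principle of Jutila's circle method \cite{Jutila}. Expansion was applied to modular hyperbolas by Bourgain \cite{Bourgain}. Our congruence is also related to the unipotent mixing problem, which Blomer and Michel \cite{BM} and Assing \cite{Assing} have studied by automorphic methods.

\subsection{Notation}
We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the Euclidean norm, and $\Lambda_\prim$ for the set of primitive vectors of a lattice $\Lambda$. The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $F$, $G$ and $\eps$, except in exponents, where they are absolute.

\section{Geometry of numbers}

By a \emph{region} we mean a bounded semialgebraic subset of $\R^k$, with $k\leq6$, defined by $O(1)$ polynomial inequalities of degree $O(1)$. By Davenport's lemma \cite{Davenport}, a region $\mathcal{R}$ lying in a cube of side $T$ contains $\vol\mathcal{R}+O(1+T^{k-1})$ integral points. Moreover, if the cube is cut into $N^k$ equal cubes, then $O(N^{k-1})$ of them meet the boundary of $\mathcal{R}$.

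A basis of a Euclidean lattice $\Lambda$ of rank $2$ is \emph{reduced} if it realizes the successive minima. If $\lambda$ is the first minimum, the vectors of such a basis have length $O(\det\Lambda/\lambda)$, and a vector of length $T$ has coordinates $O(T/\lambda)$. Our first lemma is standard.

\begin{lemma}\label{lattice}
Let $\Lambda$ be a lattice in a real plane, let $\mathcal{K}$ be a symmetric convex body, and let $\lambda$ be the first minimum of $\Lambda$ with respect to $\mathcal{K}$. Then
\[
\#(\Lambda_\prim\cap\mathcal{K})\ll1+\frac{\vol\mathcal{K}}{\det\Lambda}.
\]
For any region $\mathcal{R}\subset\mathcal{K}$, we have
\[
\#(\Lambda\cap\mathcal{R}\smallsetminus\{\mathbf{0}\})=\frac{\vol\mathcal{R}}{\det\Lambda}+O(\lambda^{-3/2}),\qquad
\#(\Lambda_\prim\cap\mathcal{R})=\frac{\vol\mathcal{R}}{\zeta(2)\det\Lambda}+O(\lambda^{-3/2}).
\]
\end{lemma}

\begin{proof}
Let $\lambda'$ be the second minimum, so that $\lambda\lambda'\asymp\det\Lambda/\vol\mathcal{K}$. In a suitable basis of $\Lambda$, the body $\mathcal{K}$ lies in a rectangle with sides $O(1/\lambda)$ and $O(1/\lambda')$. It contains at most two primitive vectors if $\lambda'>1$, and $O(1/\lambda\lambda')$ lattice points otherwise. In the second estimate the error is $O(\lambda^{-1})$ if $\lambda\leq1$, by Davenport's lemma, and it is $O(\lambda^{-2})$ if $\lambda>1$, since the left-hand side then vanishes. The third estimate follows by M\"obius inversion.
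\end{proof}

Heath-Brown \cite{HB} has shown that the smallest point of a conic governs the onset of the asymptotic behaviour of its counting function. We need the following uniform version of this principle.

\begin{lemma}\label{conic}
Let $f$ be a nonsingular isotropic ternary quadratic form with integral coefficients of size $O(X)$, where $X\geq2$. Let $m$ be the least height of a rational point on the conic $f=0$. Then $m\ll X$, and there is a constant $c_f\ll X^\eps/m$ such that, for all $Y>0$,
\[
\#\{\y\in\PP^2(\Q):f(\y)=0,\ H(\y)\leq Y\}=c_fY+O\left(X^\eps(Y/m)^{3/4}\right).
\]
\end{lemma}

\begin{proof}
The bound $m\ll X$ is due to Cassels \cite{Cassels}. Projecting from a smallest point, we parametrize the conic by a triple $\psi$ of linearly independent integral binary quadratic forms with coefficients $O(X^2)$. Let $d\neq0$ be the determinant of their coefficients. The monomials $du_1^2$ and $du_2^2$ are combinations of these forms with integral coefficients $O(X^4)$. Hence $\gcd\psi(\bu)\mid d$ for $\bu\in\Z^2_\prim$, and $X^{-4}\ll|\psi|\ll X^2$ on the unit circle. The number to be estimated is
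\begin{equation}\label{conic sum}
\frac12\sum_{kl\mid d}\mu(l)\,\#\{\bu\in\Z^2_\prim:kl\mid\psi(\bu),\ |\psi(\bu)|\leq kY\}.
\end{equation}

Call a \emph{ball} the set of primitive vectors of $\Z_p^2$ lying in a lattice $\Z_p\bu_0+p^a\Z_p\bu_1$, where $(\bu_0,\bu_1)$ is a basis of $\Z_p^2$ and $a\geq0$. Two balls are nested or disjoint. A primitive binary quadratic form has at most two zeros in $\PP^1(\F_p)$, and the set where a quadratic polynomial on $\Z_p$ is divisible by $p^j$ is a union of at most two discs. Therefore the condition $p^j\mid\psi(\bu)$ defines a disjoint union of at most $12$ balls. Evaluating $\psi$ at $\bu_0$ and $\bu_0\pm p^a\bu_1$ shows that $p^j\mid2\psi$ on the whole lattice attached to such a ball. Thus the set of $\bu\in\Z^2_\prim$ with $kl\mid\psi(\bu)$ is a disjoint union of $O(X^\eps)$ sets $\Gamma\cap\Z^2_\prim$, where $\Gamma$ is a lattice whose index divides a power of $d$ and on which $kl\mid2\psi$. In particular $|\psi(\bu)|\geq km/2$ for all non-zero $\bu\in\Gamma$.

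Next, we write $\|\psi\|^2=\phi_1\phi_2$ with positive definite real quadratic forms $\phi_1,\phi_2$. On the unit circle we have $\max\phi_1\max\phi_2\ll\max\|\psi\|^2$, so each $\phi_i$ varies there by a factor $X^{O(1)}$. Hence only $O(\log X)$ of the cones $\mathcal{C}_j=\{\bu\neq\mathbf{0}:4^j\leq\phi_2(\bu)/\phi_1(\bu)<4^{j+1}\}$ are non-empty. The form $\Psi_j=2^j\phi_1+2^{-j}\phi_2$ satisfies $\Psi_j\geq2|\psi|$ everywhere, and $\Psi_j\leq5|\psi|$ on $\mathcal{C}_j$.

We split \eqref{conic sum} according to $\Gamma$ and $j$, and we remove the primitivity condition by M\"obius inversion. For squarefree $e$, we must count the points of $\Gamma\cap e\Z^2$ in the region $\{\bu\in\mathcal{C}_j:|\psi(\bu)|\leq kY\}$. This region has area proportional to $Y$ and lies in the ellipse $\Psi_j\leq5kY$. With $e'=e/\gcd(e,d)$ we have $\Gamma\cap e\Z^2\subset e'\Gamma$, so $\Psi_j\geq e'^2km$ at the non-zero points of this lattice. Lemma \ref{lattice} gives an error $O(e'^{-3/2}(Y/m)^{3/4})$. Summing over all the parameters proves the formula, and taking $Y=m/2$ in it gives the bound for $c_f$.
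\end{proof}

We shall also use the following elementary fact.

\begin{lemma}\label{span}
Let $r$ be a large prime. Any set of more than $r^{3/4}$ integral $2\times2$ matrices, of determinant $r$ and with entries at most $r^{2/3}$ in absolute value, spans $M_2(\Q)$.
\end{lemma}

\begin{proof}
Otherwise the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in the set satisfy a non-trivial relation $k_1a+k_2b+k_3c+k_4d=0$ with integers $k_i\ll r^2$. After permuting rows and columns, we may assume that $k_4\neq0$ and $ad-bc=\pm r$. Then
\[
(k_4b+k_3a)(k_4c+k_2a)=(k_2k_3-k_1k_4)a^2\mp k_4^2r.
\]
The right-hand side vanishes for at most two values of $a$, and each of these gives $O(r^{2/3})$ matrices. Any other value gives $O(r^\eps)$ matrices, by the divisor bound. The set therefore has $O(r^{2/3+\eps})$ elements, a contradiction.
\end{proof}

\section{A bilinear congruence}\label{congruence}

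We start by recording the theorem of Bourgain and Gamburd in the form that we need.

\begin{lemma}\label{expansion}
There is an absolute constant $\delta_0>0$ with the following property. Let $p$ be a large prime, and let $\mu$ be a probability measure on $\SL_2(\F_p)$ giving mass less than $p^{-1/10000}$ to every coset of every proper subgroup. For all functions $f,h:\PP^1(\F_p)\to\R$ with $\sum_\xi h(\xi)=0$, we have
\[
\Big|\sum_g\mu(g)\sum_\xi f(\xi)h(g\xi)\Big|\leq p^{-\delta_0}\|f\|_2\|h\|_2.
\]
\end{lemma}

\begin{proof}
The flattening lemma of \cite{BG}, as stated in \cite[Lemma 3]{Bourgain}, is the following. Let $K<p^{1/10}$ be large and let $\nu$ be a symmetric probability measure on $\SL_2(\F_p)$ giving mass less than $1/K$ to every coset of every proper subgroup. If $\|\nu\|_2>Kp^{-3/2}$, then $\|\nu*\nu\|_2<K^{-c_0}\|\nu\|_2$, where $c_0>0$ is absolute.

We apply this with $K=p^{1/10000}$ to the convolution powers of $\nu=\check\mu*\mu$, where $\check\mu(g)=\mu(g^{-1})$. We find $k=O(1)$ with $\|\nu^{*k}\|_2\leq Kp^{-3/2}$. The representation $\pi$ on functions of sum zero is irreducible of dimension $p$, so Plancherel's formula gives $p\|\pi(\mu)\|^{4k}\leq p^3\|\nu^{*k}\|_2^2\leq K^2$, as required.
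\end{proof}

For large $P$, let $\mathcal{N}(P)$ be the set of products $n=pqr$ of three primes such that
\[
P^{750}<p\leq2P^{750},\qquad P^{25}<q\leq2P^{25},\qquad P<r\leq2P.
\]
The next lemma is the main tool of this article.

\begin{lemma}\label{key}
There is an absolute constant $\kappa>0$ with the following property. Let $P$ be large and $n=pqr\in\mathcal{N}(P)$. Let $b\in M_2(\Z)$ have determinant coprime to $n$, and assume that
\begin{equation}\label{no small}
\bu^Tb\bv\not\equiv0\bmod p\quad\text{for all $\bu,\bv\in\Z^2$ with $0<|\bu|,|\bv|\leq p^{1/10}$}.
\end{equation}
Set $\Lambda(\bu)=\{\bv\in\Z^2:\bu^Tb\bv\equiv0\bmod n\}$. Let $1\leq K\leq P^\kappa$, let $\Gamma\subset\Z^2$ be a lattice of index at most $K$, and let $\Omega\subset[-K\sqrt n,K\sqrt n]^4$ be a region, with slices $\Omega_\bu=\{\bv:(\bu,\bv)\in\Omega\}$. Then
\[
S(\Omega):=\sum_{\bu\in\Gamma\cap\Z^2_\prim}\left(\#(\Lambda(\bu)_\prim\cap\Omega_\bu)-\frac{\vol\Omega_\bu}{\zeta(2)n}\right)\ll\frac nK.
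\]
\end{lemma}

\begin{proof}
It is enough to prove that
\begin{equation}\label{squares}
S(\mathcal{A}\times\mathcal{B})\ll nK^{-21}
\end{equation}
for all squares $\mathcal{A},\mathcal{B}\subset[-K\sqrt n,K\sqrt n]^2$. Indeed, let us cut the ambient cube into $O(K^{20})$ cubes of side $\asymp\sqrt n/K^4$. Those inside $\Omega$ contribute $O(n/K)$. For each of the $O(K^{15})$ cubes meeting the boundary, the volume terms add up to $O(nK^{-16})$, and by \eqref{squares} so do the counting terms.

\emph{Step 1: solving the congruence modulo $qr$.} For $s\in\{q,r\}$, we choose a positively oriented reduced basis in each of the $s+1$ sublattices of $\Z^2$ of index $s$. Let $\mathcal{R}_s$ be the set of matrices having these bases as columns. They have determinant $s$. Let $\mathcal{T}$ be the set of $t=(\alpha,\alpha',\beta,\beta')\in\mathcal{R}_q^2\times\mathcal{R}_r^2$ such that
\[
\alpha^Tb\alpha'\equiv0\bmod q,\qquad\beta^T\alpha^Tb\alpha'\beta'\equiv0\bmod r.
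\]
The first condition defines a bijection $\alpha\mapsto\alpha'$, and for fixed $\alpha$ the second defines a bijection $\beta\mapsto\beta'$. We put $b_\alpha=\alpha^Tb\alpha'$, $M_t=\alpha\beta$ and $M_t'=\alpha'\beta'$. The lattices $M_t\Z^2$ run exactly once over the sublattices of index $qr$. The matrix
\[
g_t=\begin{pmatrix}0&-1\\1&0\end{pmatrix}(M_t^TbM_t')^T\bmod p
\]
sends a point of $\PP^1$ to its right orthogonal for the form $M_t^TbM_t'$. Its determinant is non-zero and independent of $t$.

For $\xi\in\PP^1(\F_p)$, let $\Gamma_\xi\subset\Z^2$ be the corresponding lattice of index $p$. A primitive vector $\bu$ lies in $M_t\Gamma_\xi$ for exactly one pair $(t,\xi)$, and then $\Lambda(\bu)=M_t'\Gamma_{g_t\xi}$. Hence
\begin{equation}\label{correlation}
S(\mathcal{A}\times\mathcal{B})=\sum_{t\in\mathcal{T}}\sum_{\xi\in\PP^1(\F_p)}f_t(\xi)\left(h_t(g_t\xi)-\bar h\right),
\end{equation}
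where
\[
f_t(\xi)=\#(M_t\Gamma_\xi\cap\Gamma\cap\Z^2_\prim\cap\mathcal{A}),\quad
h_t(\xi)=\#((M_t'\Gamma_\xi)_\prim\cap\mathcal{B}),\quad
\bar h=\frac{\vol\mathcal{B}}{\zeta(2)n}.
\]
By lemma \ref{lattice}, these three quantities are $O(K^2)$.

Set $J=K^{13}$, and take $\kappa$ small enough that $J\leq P^{1/6}$. We call $t$ \emph{good} if the entries of $\alpha,\alpha'$ are at most $J\sqrt q$ and those of $\beta,\beta'$ are at most $J\sqrt r$, in absolute value. If a matrix of $\mathcal{R}_s$ has an entry larger than $J\sqrt s$, its lattice contains a non-zero vector of length $O(\sqrt s/J)$, and this vector determines the lattice. So all but $O(qr/J^2)$ elements of $\mathcal{T}$ are good, and the others contribute $O(nK^{-22})$ to \eqref{correlation}.

\emph{Step 2: among good $t$, at most $2q^{3/4}$ values of $\alpha$ give the same matrix $b_\alpha$ modulo $p$ up to scalars.} Assume the contrary. The $b_\alpha$ have the same determinant, so proportional ones agree up to sign. Thus more than $q^{3/4}$ of them are congruent to a single invertible matrix $b_0$. By lemma \ref{span}, three of the corresponding matrices $\alpha_1,\alpha_2,\alpha_3$ are linearly independent. We choose integers $k_i$, not all zero and with $|k_i|\leq2q^{4/3}$, such that the first column of $\alpha_*=\sum k_i\alpha_i$ vanishes. The second column $\bu$ then satisfies $0<|\bu|\leq6q^2$. Since $q\alpha_i^Tb\equiv b_0\adj(\alpha_i')$, we have
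\[
q\alpha_*^Tb\equiv b_0\alpha_{**}\bmod p,\qquad\text{where }\alpha_{**}=\sum k_i\adj(\alpha_i').
\]
So $\alpha_{**}$ has rank one modulo $p$. A non-zero column $\bv$ of $\adj(\alpha_{**})$ satisfies $\alpha_{**}\bv\equiv\mathbf{0}\bmod p$ and $|\bv|\leq6q^2$. It follows that $\bu^Tb\bv\equiv0\bmod p$, which contradicts \eqref{no small}.

\emph{Step 3: non-concentration.} We claim that, for all $\xi,\xi'\in\PP^1(\overline{\F}_p)$,
\begin{equation}\label{nonconcentration}
\#\{t\text{ good}:g_t\xi=\xi'\}\ll qr^{3/4}.
\end{equation}
The condition says that $\beta'\xi'$ is the right orthogonal of $\beta\xi$ for $b_\alpha$. Prescribing the point $\beta\xi$ imposes a non-trivial linear condition on $\beta$ modulo $p$. At most $r^{3/4}$ of our matrices $\beta$ can satisfy it. Otherwise, by lemma \ref{span}, four of them would be independent over $\Q$, and also modulo $p$ because $24r^{8/3}<p$.

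Suppose that some $\alpha$ occurs in more than $2r^{3/4}$ solutions. Then three of these solutions have distinct points $\beta\xi$. Since a M\"obius transformation is determined by three values, the three pairs $(\beta,\beta')$ determine $b_\alpha$ modulo $p$ up to scalars. There are at most $(r+1)^6$ choices for these pairs, so by step 2 there are $O(r^6q^{3/4})$ such $\alpha$. The left-hand side of \eqref{nonconcentration} is thus $O(qr^{3/4}+r^7q^{3/4})$, and the claim follows because $q\asymp r^{25}$.

\emph{Step 4: conclusion.} For good $t$, the matrices $M_t/\sqrt{qr}$ and $M_t'/\sqrt{qr}$ lie in $\SL_2(\R)$ and have entries $O(J^2)$. We divide the good $t$ into $O(K^{O(1)}P^{8/100})$ classes, in each of which these eight entries vary by at most $P^{-1/100}$ and $M_t$ is constant modulo $[\Z^2:\Gamma]$. The classes with fewer than $qrP^{-1/10}$ elements contribute $O(K^{O(1)}nP^{-1/50})$ to \eqref{correlation}. Let $\mathcal{S}$ be one of the other classes, and fix $t_0\in\mathcal{S}$.

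The parallelograms $M_t^{-1}\mathcal{A}$ and $M_t'^{-1}\mathcal{B}$ lie within $O(K^{O(1)}\sqrt p)$ of the origin, so they contain no non-zero vector divisible by $p$. Hence $h_t(\xi)$ is the number of vectors of $\Z^2_\prim\cap M_t'^{-1}\mathcal{B}$ reducing to $\xi$. By lemma \ref{lattice}, the mean value of $h_t$ is $\bar h+O(K^{O(1)}p^{-1/4})$. Similarly, $f_t(\xi)$ counts the $\bw\in\Z^2_\prim\cap M_t^{-1}\mathcal{A}$ reducing to $\xi$ for which $M_t\bw\in\Gamma$ and neither $q$ nor $r$ divides $M_t\bw$. The condition $M_t\bw\in\Gamma$ does not depend on $t\in\mathcal{S}$, and the last condition excludes $O(K^2p/r)$ vectors in all. As $t$ runs over $\mathcal{S}$, the vertices of the two parallelograms move by $O(KP^{-1/100}\sqrt p)$. Therefore
\[
\|f_t-f_{t_0}\|_1+\|h_t-h_{t_0}\|_1\ll K^{O(1)}pP^{-1/100}.
\]
In \eqref{correlation} we may thus replace $f_t$, $h_t$ and $\bar h$ by $f_{t_0}$, $h_{t_0}$ and the mean value of $h_{t_0}$, at a cost of $O(K^{O(1)}pP^{-1/100})$ for each $t\in\mathcal{S}$.

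Let $\mu$ be the image of the uniform measure on $\mathcal{S}$ under $t\mapsto g_{t_0}^{-1}g_t\in\SL_2(\F_p)$. By Dickson's classification, a proper subgroup of $\SL_2(\F_p)$ lies in a Borel subgroup or in the normalizer of a torus, or has projective image of order at most $60$. In each case it has an orbit of size at most $60$ on $\PP^1(\overline{\F}_p)$. By \eqref{nonconcentration}, any coset of it has mass $O(r^{-1/4}P^{1/10})$, which is less than $p^{-1/10000}$. Lemma \ref{expansion} now bounds the modified sum over $\mathcal{S}$ by $O(K^4p^{1-\delta_0}\#\mathcal{S})$. Altogether,
\[
S(\mathcal{A}\times\mathcal{B})\ll nK^{-22}+K^{O(1)}n\left(P^{-1/100}+p^{-\delta_0}\right),
\]
which gives \eqref{squares} if $\kappa$ is small enough.
\end{proof}

\section{The two fibrations}\label{fibrations}

\subsection{Geometric preliminaries}

The forms $Q_i$ have no common zero in $\PP^2(\overline{\Q})$. Indeed, at such a zero $\y$ the three gradients would be orthogonal to $\y$, and a linear relation $\x$ between them would give a singular point of $V$. In particular the $Q_i$ are linearly independent, $\bQ$ defines a finite endomorphism of $\PP^2$ of degree $4$, and $\Delta\neq0$ by Bertini's theorem. By the Nullstellensatz, there are integers $D,N\geq1$ such that the $Dy_i^N$ lie in the ideal $(Q_0,Q_1,Q_2)$ of $\Z[\y]$. Thus, for $\y\in\Z^3_\prim$, the integer $g(\y)=\gcd\bQ(\y)$ divides $D$, and the lattice
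\[
\Lambda_\y=\{\x\in\Z^3:F(\x,\y)=0\}
\]
has determinant $\|\bQ(\y)\|/g(\y)\asymp|\y|^2$.

For $\bl\in\Z^3_\prim$, let $L_{\bl}=\{\y\in\Z^3:\bl\cdot\y=0\}$, a lattice of determinant $\|\bl\|$. Let $S_{\bl}\simeq\Z^3$ be the group of integral quadratic forms on $L_{\bl}$, and let $\res_{\bl}:\Z^3\to S_{\bl}$ send $\x$ to the restriction of $F(\x,\cdot)$. The determinant of the coefficients of the three binary forms $Q_i(u_1\ba_1+u_2\ba_2)$ is an $\SL_2$-invariant of degree $6$ in $(\ba_1,\ba_2)$. It therefore equals $C(\ba_1\wedge\ba_2)$ for an integral cubic form $C$, the classical Cayleyan of the net of conics. We have $\det\res_{\bl}=\pm C(\bl)$.

\begin{lemma}\label{cayleyan}
The form $C$ is non-zero and has an absolutely irreducible factor of multiplicity one. For all $\bl\in\Z^3_\prim$, the first two elementary divisors of $\res_{\bl}$ divide $D$.
\end{lemma}

\begin{proof}
The zeros of $C$ are the lines contained in a conic of the net. Since $\Delta\neq0$, they form a family of dimension at most one, so $C\neq0$. A general fiber of $\bQ$ consists of four distinct points cut out by two conics of the net. The six lines joining them are zeros of $C$ and are not concurrent. Hence $C$ is not the cube of a linear form, and it has a simple factor.

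If $p^j$ divides the second elementary divisor, the restrictions of the $Q_i$ to $L_{\bl}$ are congruent modulo $p^j$ to multiples of a single form. This form has a zero $\y$, with integral coordinates in a finite extension of $\Q_p$, one of which is a unit. Then $p^j\mid\bQ(\y)$, whence $p^j\mid D$.
\end{proof}

\subsection{The conics}

We define $N_V(X,Y)$ in the same way as $N_U(X,Y)$, and we put $A_i(T)=\sum_{H(\z)\leq T}c_i(\z)$ for $i\in\{1,2\}$.

\begin{lemma}\label{first fibration}
Let $X,Y\geq1$. The points with $\Delta(\x)=0$ contribute $O(X^2+X^{3/4}Y^2)$ to $N_V(X,Y)$, and
\begin{equation}\label{upper}
N_V(X,Y)\ll X^{2+\eps}Y+X^{3/4}Y^2.
\end{equation}
If $Y\geq X$, then
\begin{equation}\label{large Y}
N_U(X,Y)=A_1(X)Y+O\left(X^{2+\eps}Y(X/Y)^{1/4}\right).
\end{equation}
\end{lemma}

\begin{proof}
There are $O(X^2)$ singular conics with $H(\x)\leq X$, and those which do not split over $\Q$ have one rational point. Suppose that $F(\x,\cdot)$ is a multiple of the product of the primitive linear forms $\bl$ and $\bl'$, so that $|\bl||\bl'|\ll|\x|$. By lemma \ref{cayleyan}, the vector $\x$ generates the kernel of both $\res_{\bl}$ and $\res_{\bl'}$. Thus $\bl$ determines $\pm\x$. Moreover $\res_{\bl'}$ has entries $O(|\bl'|^2)$ in a reduced basis, so $|\x|\ll|\bl'|^4$, whence $|\bl|\ll X^{3/4}$. The line $\bl$ carries $O(1+Y^2/|\bl|)$ points of height at most $Y$, and $C$ has $O(T^2)$ zeros with $|\bl|\leq T$. This proves the first assertion.

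For a nonsingular conic with a rational point, let $m_\x\ll X$ be the least height of such a point. Lemma \ref{lattice} gives
\[
N_V(X,M)\ll\sum_{0<|\y|\leq M}\left(1+\frac{X^2}{|\y|^2}\right)\ll X^2M\qquad(1\leq M\ll X).
\]
So $m_\x\leq M$ holds for $O(X^2M)$ points $\x$ of height at most $X$. It follows that $\sum m_\x^{-1}\ll X^{2+\eps}$ and $\sum m_\x^{-3/4}\ll X^{9/4}$. By lemma \ref{conic}, each of these conics has $O(X^\eps Y/m_\x)$ points of height at most $Y$, which gives \eqref{upper}. To obtain \eqref{large Y}, we sum the formula of lemma \ref{conic} over the conics not contained in the curve $G=0$, each of which meets that curve in $O(1)$ points.
\end{proof}

\subsection{The lines}

Let $s(\y)$ be the area of $\{\x\in[-1,1]^3:F(\x,\y)=0\}$ divided by $\|\bQ(\y)\|$. For $\y\in\Z^3_\prim$, we set $\rho(\y)=g(\y)s(\y)/\zeta(2)$ and
\[
E(\y;X)=\#\{\x\in(\Lambda_\y)_\prim:|\x|\leq X\}-\rho(\y)X^2.
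\]
If $m_\y\geq1$ is the least maximum norm of a non-zero vector of $\Lambda_\y$, lemma \ref{lattice} gives
\begin{equation}\label{trivial}
E(\y;X)\ll\min\left\{1+X^2/|\y|^2,\ (X/m_\y)^{3/2}\right\}.
\end{equation}
The fiber of $\varphi_2$ above $\y$ meets $U$ unless $G(\y)=0$ or $\y$ belongs to a certain finite set. When it meets $U$, at most three of its points lie outside $U$, and so $c_2(\y)=\rho(\y)/2$. Let $\mathcal{Y}(Y)$ be the set of $\y\in\Z^3_\prim$ with $Y/2<|\y|\leq Y$.

\begin{lemma}\label{second fibration}
We have $c>0$, and for $Y\geq1$,
\begin{equation}\label{A2}
\frac14\sum_{\y\in\Z^3_\prim,\,|\y|\leq Y}\rho(\y)=cY+O(\log2Y),\qquad A_2(Y)=cY+O(\log2Y).
\end{equation}
If $X\geq Y$, then
\begin{equation}\label{large X}
\sum_{\y\in\mathcal{Y}(Y)}|E(\y;X)|\ll X^2Y^{1+\eps}(Y/X)^{1/5}.
\end{equation}
\end{lemma}

\begin{proof}
Integrating first over $\x$, we find that
\[
\sigma_\infty=\int_{|\y|\leq1}s(\y)\,\mathrm{d}\y,\qquad
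\sigma_p=\left(1-\frac1{p^2}\right)\int_{\Z_p^3\smallsetminus p\Z_p^3}\frac{\mathrm{d}\y}{\max_i|Q_i(\y)|_p}.
\]
These numbers are positive, and $\sigma_p=(1-p^{-2})(1-p^{-3})$ for $p\nmid D$, so $c>0$. The function $s$ is homogeneous of degree $-2$ and Lipschitz on the unit sphere. Its sum over the non-zero $\y$ with $|\y|\leq Y$ in a given class modulo $D$ is therefore $\sigma_\infty Y/D^3+O(\log2Y)$. For primitive $\y$, the value $g(\y)$ only depends on this class. The first formula in \eqref{A2} follows by M\"obius inversion over the integers coprime to $D$. The $\y$ whose fiber misses $U$ lie on a curve and contribute $O(\log2Y)$, which gives the second formula.

Let $Z=(X/Y)^{1/5}$. By \eqref{trivial}, the $\y$ with $m_\y>Y/Z$ contribute $\ll Y^3(XZ/Y)^{3/2}=X^2Y/Z$ to \eqref{large X}. Other vectors $\y$ can only exist if $Z\leq Y$. By \eqref{trivial} and \eqref{upper}, they contribute
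\[
\ll\frac{X^2}{Y^2}N_V(Y/Z,Y)\ll X^2Y\left(Y^\eps Z^{-2}+Y^{-1/4}Z^{-3/4}\right)\ll\frac{X^2Y^{1+\eps}}Z.\qedhere
\]
\end{proof}

\section{The critical range}\label{critical}

Our goal in this section is to exhibit cancellation among the errors $E(\y;X)$.

\begin{proposition}\label{proposition}
There is an absolute constant $\theta\in(0,1/10)$ such that, for $Y\geq1$ and $1\leq X\leq Y^{1+\theta}$,
\[
\sum_{\y\in\mathcal{Y}(Y)}E(\y;X)\ll Y^{3-3\theta}.
\]
\end{proposition}

We may assume that $Y$ is large and that $\kappa\leq1$ in lemma \ref{key}. We write $\mathcal{Y}=\mathcal{Y}(Y)$ and we set
\[
P=Y^{1/10000},\qquad R=P^{\kappa/5},\qquad Z=R^{1/60}.
\]
We define $\theta$ by $Z=Y^\theta$. Then $X\leq ZY$, and $E(\y;X)\ll Z^2$ for $\y\in\mathcal{Y}$.

\subsection{Covering by lines}

For $\bl\in\Z^3$, let $\omega(\bl)$ be the number of $n\in\mathcal{N}(P)$ all of whose prime factors divide $C(\bl)$ exactly once. We have $\omega(\bl)\ll1$ for $|\bl|\leq Y$. The function $\omega$ is periodic, and its mean value $\bar\omega$ satisfies
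\begin{equation}\label{omega}
(\log Y)^{-3}\ll\bar\omega\ll1.
\end{equation}
Indeed, the density of the $\bl$ for which a large prime $p$ exactly divides $C(\bl)$ is $O(1/p)$. If $p$ splits completely in the field of definition of the simple factor given by lemma \ref{cayleyan}, the curve $C=0$ has $\gg p$ smooth points over $\F_p$ by Weil's bound, and the density is $\gg1/p$. So \eqref{omega} follows from the Chinese remainder theorem and Chebotarev's theorem.

For $\y\in\mathcal{Y}$, we put
\[
W(\y)=\sum_{\substack{\bl\in(L_\y)_\prim\\\|\bl\|^2\leq R\|\y\|}}\omega(\bl),\qquad W_0=\frac{\pi R\,\bar\omega}{\zeta(2)}.
\]

\begin{lemma}\label{covering}
We have $\sum_{\y\in\mathcal{Y}}|W(\y)-W_0|\ll R^{9/10}Y^3$.
\end{lemma}

\begin{proof}
By lemma \ref{lattice}, $W(\y)\ll R$. Let $J=R^{1/20}$. The number of $\y\in\mathcal{Y}$ such that $L_\y$ contains a non-zero vector of length at most $\sqrt Y/J$ is
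\[
\ll\sum_{0<\|\bl\|\leq\sqrt Y/J}\left(1+\frac{Y^2}{\|\bl\|}\right)\ll\frac{Y^3}{J^2},
\]
so these $\y$ may be ignored. For the others, lemma \ref{lattice} shows that the sum defining $W(\y)$ has $\pi R/\zeta(2)+O(J^{3/2}R^{3/4})$ terms. Hence $W(\y)-W_0=W'(\y)+O(R^{9/10})$, where $W'$ is defined as $W$ but with $\omega'=\omega-\bar\omega$ in place of $\omega$.

Such a $\y$ equals $\bl_1\wedge\bl_2$ for a reduced basis of $L_\y$. We have $|\bl_1|,|\bl_2|\leq T$, and the vectors in the sum have coordinates at most $T'$, for suitable $T\asymp J\sqrt Y$ and $T'\asymp J\sqrt R$. By positivity,
\[
\sum_\y W'(\y)^2\leq\sum_{|\bl_1|,|\bl_2|\leq T}\Bigg(\sum_{\substack{\ba\in\Z^2_\prim,\ |\ba|\leq T'\\\|a_1\bl_1+a_2\bl_2\|^2\leq R\|\bl_1\wedge\bl_2\|}}\omega'(a_1\bl_1+a_2\bl_2)\Bigg)^2.
\]
We expand the square as a sum over pairs $(\ba,\ba')$. Those with $\ba'=\pm\ba$ contribute $\ll T^6T'^2\ll R^{7/5}Y^3$. For any other pair, $(\bl_1,\bl_2)$ runs over a region, and $0<|\det(\ba,\ba')|<P$. We write $\omega'=\sum_n\omega'_n$, where $\omega_n'$ is bounded, periodic modulo $n^2$ and of mean zero. For $n,n'\in\mathcal{N}(P)$, the determinant $\det(\ba,\ba')$ is invertible modulo $(nn')^2$. Thus $\omega_n'(a_1\bl_1+a_2\bl_2)\,\omega_{n'}'(a_1'\bl_1+a_2'\bl_2)$ has mean zero. By Davenport's lemma, applied in each residue class, its sum over the region is $O((nn')^2T^5)$. Since $n,n'\ll P^{776}$, these pairs contribute $\ll T'^4P^{4656}T^5\ll Y^3$ in all. Cauchy's inequality now gives $\sum_\y|W'(\y)|\ll R^{7/10}Y^3$.
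\end{proof}

It follows that
\begin{equation}\label{after covering}
W_0\sum_{\y\in\mathcal{Y}}E(\y;X)=\sum_{\bl\in\Z^3_\prim}\omega(\bl)\sum_{\substack{\y\in\mathcal{Y}\cap L_{\bl}\\R\|\y\|\geq\|\bl\|^2}}E(\y;X)+O(Z^2R^{9/10}Y^3).
\end{equation}
Only vectors with $\|\bl\|^2\ll RY$ occur, and the inner sum has $O(Y^2/\|\bl\|)$ terms. There are $O(T^2Y^{1/2})$ vectors with $|\bl|\leq T$ and $|C(\bl)|<Y^{3/2}$. To see this, one makes a unimodular change of variables so that $\ell_0^3$ appears in $C$, and one fixes $\ell_1$ and $\ell_2$. These vectors thus contribute $O(Z^2R^{1/2}Y^3)$, and we discard them. For the remaining ones, $h=\|\bl\|$ and $d=|C(\bl)|$ satisfy
\begin{equation}\label{sizes}
Y^{1/2}\ll h\ll(RY)^{1/2},\qquad Y^{3/2}\leq d\ll(RY)^{3/2}.
\end{equation}

\subsection{Parametrization above a line}

We fix such a vector $\bl$ and write $L=L_{\bl}$. For $\y\in L\otimes\R$, let $\y^*$ be the linear form $\det(\y,\cdot)$, the determinant being taken in a fixed basis of $L$. It has Euclidean norm $\|\y\|/h$. We define a symmetric bilinear map with values in $\R^3$ by
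\[
\Phi(\y,\z)=\res_{\bl}^{-1}(\y^*\z^*).
\]
In an orthonormal basis of $L\otimes\R$, the matrix of $\res_{\bl}$ has entries $O(1)$ and determinant $\pm d/h^3$. Hence
\begin{equation}\label{Phi}
\frac{\|\y\|\|\z\|}{h^2}\ll|\Phi(\y,\z)|\ll\frac{h\|\y\|\|\z\|}d.
\end{equation}

Let $A$ be the cokernel of $\res_{\bl}$. It has order $d$, and by lemma \ref{cayleyan} its $e$-torsion has order $O(e)$ for every $e\geq1$. For $\y,\z\in L$, let $\langle\y,\z\rangle\in A$ be the class of $\y^*\z^*$. If $\y\in L_\prim$, evaluation at $\y$ maps $S_{\bl}$ onto $\Z$, and its kernel is $\{\y^*\z^*:\z\in L\}$. This has two consequences for such $\y$.
\begin{enumerate}
\item[(a)] The map $\Phi(\y,\cdot)$ is an isomorphism from $\{\z\in L:\langle\y,\z\rangle=0\}$ onto $\Lambda_\y$.
\item[(b)] The subgroup $\langle\y,L\rangle$ has index $g(\y)\leq D$ in $A$.
\end{enumerate}

Let $n=pqr$ be one of the integers counted by $\omega(\bl)$, and write $d=mn$. Then $\gcd(m,n)=1$ and $A\simeq A'\oplus\Z/n\Z$, where $\#A'=m$. We denote by $\langle\cdot,\cdot\rangle'$ and $b$ the two components of $\langle\cdot,\cdot\rangle$. By (b), the form $b$ is nondegenerate modulo each of $p$, $q$ and $r$.

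Each primitive vector of $L$ lies in exactly one lattice of the shape $\mathcal{L}=\Z\y_0+mL$ with $\y_0\in L_\prim$. There are $O(mY^\eps)$ of these lattices, and to each of them we attach
\[
\mathcal{M}=\{\z\in L:\langle\y_0,\z\rangle'=0\}=\{\z\in L:\langle\mathcal{L},\z\rangle'=0\}.
\]
Both $\mathcal{L}$ and $\mathcal{M}$ contain $mL$, so $b$ remains nondegenerate on $\mathcal{L}\times\mathcal{M}$. We have $\det\mathcal{L}=hm$ and, by (b), $\det\mathcal{M}\asymp hm$. We fix reduced bases of $\mathcal{L}$ and $\mathcal{M}$. For $\y\in\mathcal{L}_\prim$, we set $\Lambda(\y)=\{\z\in\mathcal{M}:b(\y,\z)=0\}$ and
\[
E'(\y)=\#\{\z\in\Lambda(\y)_\prim:|\Phi(\y,\z)|\leq X\}-\frac{\vol\{\z\in L\otimes\R:|\Phi(\y,\z)|\leq X\}}{\zeta(2)\det\Lambda(\y)}.
\]
By (a), we have $E'(\y)=E(\y;X)$ whenever $\y$ is also primitive in $L$.

\subsection{Proof of proposition \ref{proposition}}

We have split the main sum in \eqref{after covering} according to triples $(\bl,n,\mathcal{L})$. Let $n_0=P^{776}$, so that $n\asymp n_0$. By \eqref{sizes} there are $O(R^3Y^{3+\eps}/n_0)$ triples. Since $hm\gg Y^2/n$, each of them accounts for $O(n_0)$ vectors $\y$.

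We call a triple \emph{skew} if $\mathcal{L}$ or $\mathcal{M}$ contains a non-zero vector of length at most $\sqrt{hm}/R^2$. We call it \emph{degenerate} if it is not skew and if the matrix of $b$ in our reduced bases violates \eqref{no small}. The other triples are called \emph{regular}.

We start with an observation. A primitive vector of $\mathcal{L}$ or $\mathcal{M}$ can be written $e\bw$ with $\bw\in L_\prim$ and $e\mid m$. For given $\bl$, $n$, $e$ and $\bw$, we have
\begin{equation}\label{multiplicity}
\#\{\mathcal{L}:e\bw\in\mathcal{L}\text{ or }e\bw\in\mathcal{M}\}\ll eY^\eps.
\end{equation}
Indeed, the two conditions read $\det(\y_0,e\bw)\equiv0\bmod m$ and $e\langle\y_0,\bw\rangle'=0$. Each confines $\y_0$ to a subgroup of $L/mL$ of index $\gg m/e$; for the second one this follows from (b) and the bound for the $e$-torsion of $A$. Such a subgroup has $O(em)$ elements, and each $\mathcal{L}$ has $\gg m^{1-\eps}$ generators modulo $mL$.

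\emph{Skew triples.} By \eqref{multiplicity} and lemma \ref{lattice}, the number of skew triples with given $\bl$ and $n$ is
\[
\ll Y^\eps\sum_{e\mid m,\ e\leq\sqrt{hm}}e\left(1+\frac m{R^4e^2}\right)\ll Y^{\eps}\left(\sqrt{hm}+\frac m{R^4}\right)\ll\frac{mY^\eps}{R^4},
\]
because $h/m\ll Y^{-1/2}$. By \eqref{sizes}, their total contribution is $O(Z^2Y^{3+\eps}/R)$.

\emph{Degenerate triples.} Here the basis vectors have length $O(R^2\sqrt{hm})$. So there are $\y\in\mathcal{L}_\prim$ and a non-zero $\z\in\mathcal{M}$, both of length $O(p^{1/10}R^2\sqrt{hm})$, with $b(\y,\z)\equiv0\bmod p$. Then $qr\langle\y,\z\rangle=0$, so $\x=qr\,\Phi(\y,\z)$ is a non-zero integral vector with $F(\x,\y)=0$. By \eqref{sizes} and \eqref{Phi}, we have $|\x|\ll R^4h^2p^{-4/5}$ and $|\y|\ll R^3Yp^{-2/5}$. Thus $|\x|\leq X_1$ and $|\y|\leq Y_1$, where
\[
X_1\asymp R^5YP^{-600},\qquad Y_1\asymp R^3YP^{-300}.
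\]
We write $\y=e\bw$ as above, and we count the triples with $T/2<|\bw|\leq T$. By \eqref{upper}, the number of possible $\bw$ is
\[
\ll\min\{T^3,N_V(X_1,T)\}\ll X_1^{1+\eps}T^2,
\]
as one sees by considering $T\leq X_1$ and $T>X_1$ separately. Given $\bw$, there are $O(RY/T)$ choices for $\bl\in(L_\bw)_\prim$, then $O(1)$ choices for $n$ and $O(Y^\eps)$ for $e\mid m$. Since $e\ll Y_1/T$, the bound \eqref{multiplicity} leaves $O(Y^\eps Y_1/T)$ choices for $\mathcal{L}$. Summing over dyadic $T$, we find $O(RY^{1+\eps}X_1Y_1)$ degenerate triples. They contribute
\[
\ll Z^2n_0RY^{1+\eps}X_1Y_1\ll Z^2R^9P^{-124}Y^{3+\eps}\ll Z^2Y^3.
\]

\emph{Regular triples.} Let $\mathcal{D}$ be the set of $\y\in L\otimes\R$ with $Y/2<|\y|\leq Y$ and $R\|\y\|\geq h^2$. By M\"obius inversion, the contribution of a triple is
\[
\sum_{e\mid m}\mu(e)\sum_{\y\in\mathcal{L}_\prim\cap eL\cap\mathcal{D}}E'(\y),
\]
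and $\mathcal{L}\cap eL$ has index $e$ in $\mathcal{L}$. Consider the region
\[
\Omega=\{(\y,\z)\in\mathcal{D}\times(L\otimes\R):|\Phi(\y,\z)|\leq X\}.
\]
By \eqref{Phi}, we have $\|\z\|\ll RZY$ on $\Omega$. Since $\det\Lambda(\y)\asymp hd\gg Y^2$, lemma \ref{lattice} gives $E'(\y)\ll R^2Z^2$. The inner sum has $O(1+n/e)$ terms, so it is $O(Z^2n/R^3)$ if $e>R^5$.

Suppose now that $e\leq R^5$. The triple is not skew, so in our reduced bases the points of $\Omega$ have coordinates $\ll R^3ZY/\sqrt{hm}\ll R^4\sqrt n$. It is not degenerate, so we can apply lemma \ref{key} with $K=R^5=P^\kappa$ and $\Gamma=\mathcal{L}\cap eL$. The inner sum is therefore $O(n/R^5)$. Summing over $e$ and over the triples, we see that the regular triples contribute $O(Z^2Y^{3+\eps})$.

Inserting these three estimates in \eqref{after covering} and using \eqref{omega}, we obtain
\[
\sum_{\y\in\mathcal{Y}}E(\y;X)\ll Z^2R^{-1/10}Y^3(\log Y)^3=Y^{3-4\theta}(\log Y)^3,
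\]
and proposition \ref{proposition} follows.

\section{The asymptotic formulae}

\subsection{Proof of Theorem \ref{boxes}}

Let $\eta=\theta/6$, and assume first that $Y\leq X^{1+\theta}$. For $1\leq T\leq Y$, we have
\[
\sum_{\y\in\mathcal{Y}(T)}E(\y;X)\ll X^2T^{1-\eta}.
\]
This follows from \eqref{large X} if $X>T^{1+\theta}$. Otherwise it follows from proposition \ref{proposition}, since $X^2\geq T^{2-2\theta}$. Summing over $T=Y/2^j$ and using \eqref{A2}, we get $N_V(X,Y)=cX^2Y+O(X^2Y^{1-\eta})$. The points with $G(\y)=0$ number $O(Y^2+X^2\log2Y)$ by lemma \ref{lattice}, and those with $\Delta(\x)=0$ number $O(X^2+X^{3/4}Y^2)$ by lemma \ref{first fibration}. As $\theta<1/10$, we conclude that
\begin{equation}\label{half}
N_U(X,Y)=cX^2Y+O(X^2Y^{1-\eta})\qquad(Y\leq X^{1+\theta}).
\end{equation}
Comparing \eqref{half} with \eqref{large Y} at $Y=X^{1+\theta}$ gives
\begin{equation}\label{A1}
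A_1(X)=cX^2+O(X^{2-\eta}).
\end{equation}
Substituting \eqref{A1} back into \eqref{large Y}, we obtain $N_U(X,Y)=cX^2Y+O(X^{2-\eta}Y)$ for $Y\geq X^{1+\theta}$. This proves Theorem \ref{boxes}.

\subsection{Proof of Theorem \ref{main}}

We use the hyperbola method, in the spirit of Blomer and Br\"udern \cite{BB}. Write $u=H(\x)^2$ and $v=H(\y)$, and set $T=B^{1/20}$. By \eqref{A1}, \eqref{A2} and partial summation, the limits $\gamma_1$ and $\gamma_2$ exist, and
\[
\sum_{u\leq T}\frac{c_1(\x)}u=c\log T+\gamma_1+O(T^{-\eta/2}),\qquad
\sum_{v\leq T}\frac{c_2(\y)}v=c\log T+\gamma_2+O(T^{-1/2}).
\]
We count the points with $u\leq T$ in the fibers of $\varphi_1$, using lemma \ref{conic}, and those with $v\leq T$ in the fibers of $\varphi_2$, using \eqref{trivial}. Each of these $O(T^3)$ fibers gives an error $O(B^{3/4+\eps})$, and $O(T^2)$ points are counted twice. So the points with $\min\{u,v\}\leq T$ contribute
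\begin{equation}\label{spikes}
2cB\log T+(\gamma_1+\gamma_2)B+O(BT^{-\eta/2})
\end{equation}
to $N_{U,\mathbf{H}}(B)$.

For the other points, we cut $(T,B/T]$ into $O(\tau^{-1}\log B)$ intervals $(v_0,v_1]$ with $v_1/v_0=1+\tau$, where $\tau\asymp T^{-\eta/4}$. The set of $(u,v)$ with $v_0<v\leq v_1$ and $T<u\leq B/v$ lies between the rectangles $(T,B/v_1]\times(v_0,v_1]$ and $(T,B/v_0]\times(v_0,v_1]$, whose areas differ by $O(\tau^2B)$. By Theorem \ref{boxes}, the number of points in either rectangle is $c$ times its area, up to $O(BT^{-\eta/2})$. The points with $\min\{u,v\}>T$ therefore contribute
\[
c\int_T^{B/T}\left(\frac Bv-T\right)\mathrm{d}v+O(BT^{-\eta/4}\log B)=cB\log\frac B{T^2}-cB+O(BT^{-\eta/4}\log B).
\]
Adding \eqref{spikes}, we obtain Theorem \ref{main} with $\delta=\eta/100$.

\subsection{Proof of corollary \ref{cubic}}

The number in question is $4\sum_{j,k\leq B}N_U(B/j,B/k)$. Since $N_U(X,Y)\ll X^2Y$, the terms with $j>B^{1/4}$ contribute $O(B^{11/4}\log B)$. For $B^{3/4}\leq X\leq B$ and $1\leq Y\leq B$, we have
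\[
N_U(X,Y)=X^2A_2(Y)+O(X^2YB^{-\eta/2}).
\]
If $Y>B^{1/2}$, this follows from Theorem \ref{boxes} and \eqref{A2}. If $Y\leq B^{1/2}$, it follows from \eqref{large X}, because the fibers of $\varphi_2$ which meet $U$ have $O(Y^3)$ points outside $U$ in all. Our number is thus
\[
4\zeta(2)B^2\sum_{k\leq B}A_2(B/k)+O(B^{3-\eta/3}).
\]
Finally, Dirichlet's hyperbola identity and \eqref{A2} give
\begin{align*}
\sum_{k\leq B}A_2(B/k)&=\sum_{k\leq\sqrt B}A_2(B/k)+\sum_{H(\y)\leq\sqrt B}c_2(\y)\left\lfloor\frac B{H(\y)}\right\rfloor-\lfloor\sqrt B\rfloor A_2(\sqrt B)\\
&=B\left(c\log B+\gamma_2+c(\gamma-1)\right)+O(B^{3/4}),
\end{align*}
which proves the corollary.

\end{document}
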